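\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\psaw}{\mathsf{W}}
\newcommand{\psap}{\mathsf{P}}
\newcommand{\closes}{\text{ closes}}
\newcommand{\proj}{\mathsf{Proj}}
\newcommand{\med}{\mathrm{med}}
\newcommand{\first}{\mathrm{First}}
\newcommand{\loops}{\mathrm{Loop}}
\newcommand{\xmax}{x_{\max}}
\newcommand{\xmin}{x_{\min}}
\newcommand{\cQ}{\mathcal{Q}}

\title[Closing probability and polygon numbers]{Closing probability and polygon numbers for self-avoiding walk: \\ chaining, folding and trimming}
\author{Claude}
\date{Autonomous unpublished manuscript}

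\begin{document}

\begin{abstract}
The closing probability is the probability that a uniform $n$-step self-avoiding walk in $\Z^d$ ends next to its starting point. Let $p_n$ count self-avoiding polygons of length $n$ up to translation, and let $\mu$ be the connective constant. Hammond bounded the closing probability by $n^{-1/2+o(1)}$. For $d=2$, he improved this to $n^{-4/7+o(1)}$ on a set of positive upper density, and showed that $p_n \leq n^{-3/2+o(1)}\mu^n$ on a set of density one. We prove that
\begin{itemize}
\item for every $d \geq 2$, the closing probabilities for $N \leq n < 2N$ sum to $O\big((\log N)^2\big)$, so that they are at most $n^{-1+o(1)}$ on a set of density one;
\item for $d=2$, $p_n \leq n^{-5/3+o(1)}\mu^n$ on a set of density one, and $p_n \leq n^{-7/6+o(1)}\mu^n$ for all $n$;
\item for $d \geq 3$, $p_n \leq n^{-2+1/d+o(1)}\mu^n$ on a set of density one.
\end{itemize}
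The planar argument also shows that the mean-square end-to-end distance of self-avoiding walk on $\Z^2$ is at least $n^{1-o(1)}$.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

In low dimensions, the critical exponents of self-avoiding walk on $\Z^d$ are precisely predicted, but the known inequalities for them are weak. This paper concerns the exponents that govern how often a walk forms a polygon. The book~\cite{MS93} is our reference for classical results.

\section{The model}

Fix $d \geq 2$. By a \emph{walk} of length $n$ we mean a sequence $\gamma = (\gamma_0,\ldots,\gamma_n)$ of distinct vertices of $\Z^d$ in which consecutive terms are neighbours. Let $c_n$ be the number of such walks with $\gamma_0=0$, let $\psaw_n$ be the uniform law on them, and let $\Gamma$ denote a sample. A walk \emph{closes} if its endpoints are neighbours.

A \emph{polygon} is a cycle of the graph $\Z^d$, with no root or orientation. Let $p_n$ be the number of translation classes of polygons with $n$ edges. Deleting an edge from a polygon and orienting what remains gives a closing walk, so that, for $n \geq 2$,
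\begin{equation}\label{e.close}
\psaw_n(\Gamma \closes) = \frac{2(n+1)p_{n+1}}{c_n} \, .
\end{equation}
The connective constant $\mu = \lim_n c_n^{1/n}$ satisfies
\begin{equation}\label{e.classical}
\mu^n \leq c_n \leq e^{C\sqrt{n}} \mu^n \qquad \text{and} \qquad p_n \leq (d-1)\mu^n \, ;
\end{equation}
see~\cite{HW62} and \cite[Chapters 1 and 3]{MS93}. As in~\cite{H15}, we define $\theta_n$ for even $n \geq 4$ by $p_n = n^{-\theta_n}\mu^n$. Densities of sets of even (or odd) integers are natural densities relative to the even (or odd) integers.

\section{Main results}

Duminil-Copin, Glazman, Hammond and Manolescu~\cite{DGHM} bounded the closing probability by $n^{-1/4+o(1)}$. Hammond~\cite{H15,H19a} raised the exponent to $1/2$. For $d=2$, he reached $4/7$ on a set of upper density at least $1/1250$, and $2/3$ under the assumption that the relevant critical exponents exist~\cite{H15,H19b}. He also noted that the exponent one is the most that his snake method could deliver. Our first theorem attains this exponent for typical $n$, in every dimension and with no assumption.

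\begin{theorem}\label{t.closing}
Let $d \geq 2$. There is a constant $C = C(d)$ with the following properties.
\begin{enumerate}
\item For every $N \geq 2$,
$$
\sum_{N \leq n < 2N} \psaw_n(\Gamma \closes) \leq C (\log N)^2 \, .
$$
In particular, for each $\eps>0$, the odd $n$ with $\psaw_n(\Gamma \closes) \leq n^{-1}(\log n)^{2+\eps}$ have density one.
\item For every $n \geq 2$, $\psaw_n(\Gamma \closes) \leq C n^{-1/2}(\log n)^{1/2}$.
\end{enumerate}
\end{theorem}

We turn to polygons. In two dimensions, Madras~\cite{M95} proved that $\theta_n \geq 1/2 - o(1)$, and Hammond~\cite{H15,H18} that $\theta_n \geq 3/2 - o(1)$ on a set of density one. We improve both exponents.

\begin{theorem}\label{t.planar}
Let $d=2$. As $N \to \infty$,
$$
\sum_{n \geq N} p_n \mu^{-n} \leq N^{-2/3+o(1)} \, .
$$
For each $\eps > 0$, we have $\theta_n \geq 5/3-\eps$ on a set of even $n$ of density one, and $\theta_n \geq 7/6 - \eps$ for all large even $n$.
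\end{theorem}

For $d=3$, a generating function estimate of Madras~\cite{M91} corresponds to the exponent one. Hammond~\cite{H15,H18} obtained the exponent $2-1/d$ for a variant model, in which each edge may be traversed up to three times. The next result gives this exponent for self-avoiding polygons themselves.

\begin{theorem}\label{t.general}
Let $d \geq 2$. There is a constant $C=C(d)$ such that, for $N \geq 1$,
$$
\sum_{n \geq N} p_n \mu^{-n} \leq C N^{-(1-1/d)} \, .
$$
For each $\eps > 0$, we have $\theta_n \geq 2 - 1/d-\eps$ on a set of even $n$ of density one, and $\theta_n \geq 3/2 - 1/d - \eps$ for all large even $n$.
\end{theorem}

The summed bounds in Theorems~\ref{t.closing} and~\ref{t.general} are of interest for $d \leq 4$, since the lace expansion gives more when $d \geq 5$~\cite{HS92}.

The main tool for Theorem~\ref{t.planar} has a second use. It is an old problem to show that planar self-avoiding walk is at least diffusive. Madras~\cite{M14} proved that its mean-square end-to-end distance is at least $cn^{2/3}$. We obtain the diffusive exponent.

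\begin{theorem}\label{t.endpoint}
Let $d=2$. As $n \to \infty$, $\psaw_n\big( \Vert \Gamma_n \Vert \geq n^{1/2}/4 \big) \geq n^{-o(1)}$. Hence the mean of $\Vert \Gamma_n \Vert^2$ under $\psaw_n$ is at least $n^{1-o(1)}$.
\end{theorem}

None of these exponents is expected to be sharp. In the plane, the predicted values are $59/32$ for the closing probability, $5/2$ for $\lim \theta_n$, and $3/2$ for the mean-square distance~\cite{N82,MS93}. Sharp spatial exponents have recently been announced for the honeycomb lattice~\cite{OAI}, but those results do not cover $\Z^2$. Two nearer targets also remain open. We do not prove the bound $n^{-1+o(1)}$ for \emph{every} $n$, because we cannot exclude narrow spikes in the sequence $p_n\mu^{-n}$. Nor do we reach $\theta_n \geq 2 - o(1)$, which is what hyperscaling predicts from the trivial bound that a polygon has diameter at least of order $n^{1/d}$.

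\medskip
\noindent{\bf Earlier ideas that we use.}
Joining polygons by sliding one against another is due to Madras~\cite{M95}, and the use of the Loomis--Whitney inequality to count the joins is due to Hammond~\cite{H15}. Factorization into irreducible bridges is Kesten's~\cite{K63}. Our double folds are essentially inverse to the unfolding of zigzags in~\cite{DH13}. Lu~\cite{Lu26} has recently improved the Hammersley--Welsh bound on $\Z^2$ by showing that planarity at a turning point offsets a count of renewals. Proposition~\ref{p.fold} has a similar purpose, with a different statement and proof. Theorem~\ref{t.endpoint} inserts that proposition into the reflection argument of~\cite{M14}. Finally, the proof of Theorem~\ref{t.closing} starts from the observation behind the snake method~\cite{DGHM,H15}: a fixed walk can complete only boundedly many initial segments of another walk to a polygon.

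\medskip
\noindent{\bf The structure of the paper.}
Section~\ref{s.tools} collects notation and two simple lemmas. Part~\ref{c.polygons} proves Theorems~\ref{t.general},~\ref{t.endpoint} and~\ref{t.planar}, in this order. Part~\ref{c.closing} proves Theorem~\ref{t.closing} and may be read independently of Part~\ref{c.polygons}.

\section{Notation and tools}\label{s.tools}

\subsection{Conventions}
The positive constants $c$ and $C$ may change from line to line. They depend only on $d$ and, where one is present, on $\eps$. We write $|\gamma|$ for the length of a walk or polygon, and call $\mu^{-|\gamma|}$ its \emph{weight}. The subwalk $(\gamma_s,\ldots,\gamma_t)$ is $\gamma_{[s,t]}$, and \emph{step $a$} of $\gamma$ is the vector $\gamma_a - \gamma_{a-1}$. Walks and polygons are counted up to translation. Concatenation is denoted by $\circ$. We set
$$
\chi(z) = \sum_{n \geq 0} c_n z^n \qquad \text{and} \qquad y_m = 2p_m \mu^{-m} \, .
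$$
By~\eqref{e.classical}, $\chi(z)$ is finite for $0<z<1/\mu$, and $y_m \leq 2d$.

\subsection{High polygon numbers persist}
We need Kesten's ratio estimates~\cite{K63}, in the form of \cite[Theorems 7.3.2 and 7.3.4]{MS93}. For odd $n$, let $c_n(e_1)$ count the $n$-step walks from $0$ to $e_1$, and put $\varphi_n = c_{n+2}(e_1)/c_n(e_1)$. Then $\varphi_n \to \mu^2$, and
\begin{equation}\label{e.kesten}
\varphi_n \varphi_{n+2} \geq \varphi_n^2 - C/n \qquad \text{for all large odd $n$.}
\end{equation}
These estimates are used only for the assertions of Theorems~\ref{t.closing}--\ref{t.general} that concern every individual $n$.

\begin{lemma}\label{l.persist}
If $m$ is large and even and $y_m \geq m^{-3}$, then $y_{m+t} \geq c\, y_m$ for all even $t$ with $0 \leq t \leq (m/\log m)^{1/2}$.
\end{lemma}
\noindent{\bf Proof.}
Let $s_k = \log y_{k+2} - \log y_k$. Since $c_{k-1}(e_1) = kp_k/d$, the ratio estimates give $s_{k+2} \geq s_k - C/m$ for even $k \in [m/2,2m]$. With $r = \lfloor (m \log m)^{1/2} \rfloor$, it follows that
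$$
-C \log m \leq \log y_m - \log y_{m-2r} = \sum_{i=1}^r s_{m-2i} \leq r s_m + Cr^2/m \, .
$$
Thus $s_m \geq -C(\log m/m)^{1/2}$. The same bound, with a larger $C$, then holds for $s_{m+2i}$ when $0 \leq i \leq m^{1/2}$. Now sum over $0 \leq i<t/2$. \qed

The next lemma reduces Theorems~\ref{t.planar} and~\ref{t.general} to their displayed inequalities.

\begin{lemma}\label{l.tail}
Let $a,\eps \in (0,1)$, and suppose that $\sum_{n \geq N} p_n\mu^{-n} \leq N^{-a+o(1)}$. Then $\theta_n \geq 1+a-\eps$ on a set of density one, and $\theta_n \geq 1/2 + a - \eps$ for all large even $n$.
\end{lemma}
\noindent{\bf Proof.}
The number of even $n \in [N,2N)$ with $\theta_n < 1+a-\eps$ is at most $(2N)^{1+a-\eps}N^{-a+o(1)} = o(N)$. For the second claim we may assume that $y_n \geq n^{-3}$. Lemma~\ref{l.persist} then gives $c (n/\log n)^{1/2} y_n \leq n^{-a+o(1)}$. \qed

\part{Bounds on polygon number via chaining and folding}\label{c.polygons}

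In~\cite{M95,H15}, neighbouring polygons are merged into one by local surgery, and the place of surgery must then be located. We instead encode a chain of polygons by \emph{two} walks, which share the edges linking the polygons. No surgery is needed, and the shared edges reveal the links. Section~\ref{s.general} uses this encoding to prove Theorem~\ref{t.general}. Section~\ref{s.fold} shows that a planar walk can rarely be folded in many places. Section~\ref{s.planar} combines the two ideas to prove Theorem~\ref{t.planar}.

\section{Chains of polygons: deriving Theorem~\ref{t.general}}\label{s.general}

By Lemma~\ref{l.tail} and summation over dyadic scales, it suffices to show that
\begin{equation}\label{e.dyadic}
\sum_{N \leq n < 2N} p_n \mu^{-n} \leq C N^{-(1-1/d)} \qquad \text{for large $N$.}
\end{equation}
Let $\proj:\Z^d \to \Z^{d-1}$ delete the first coordinate. Let $\cQ$ be the set of polygons $P$ with $N \leq |P| < 2N$ and $|\proj(P)| \geq N^{1-1/d}$. The Loomis--Whitney inequality~\cite{LW49} states that the sizes of the $d$ coordinate-hyperplane projections of a finite set $S \subset \Z^d$ have product at least $|S|^{d-1}$. By symmetry, then, $\cQ$ contains at least $p_n/d$ polygons of each length $n \in [N,2N)$.

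Order $\Z^{d-1}$ lexicographically. This order is translation invariant. For $P \in \cQ$, let $\med(P)$ be the lower median of $\proj(P)$. On each side of it lie at least $V = \lfloor (N^{1-1/d}-1)/2 \rfloor$ elements of $\proj(P)$.

\begin{definition}
Let $P$ and $P'$ be translates of elements of $\cQ$. We say that $P'$ \emph{follows} $P$ if the two polygons are vertex disjoint, some edge parallel to $e_1$ joins them, and
\begin{equation}\label{e.follow}
\max \proj(P) < \med(P') \, , \qquad \med(P) < \min \proj(P') \, .
\end{equation}
\end{definition}

\begin{lemma}\label{l.follow}
For any $P,P' \in \cQ$, at least $V$ translates of $P'$ follow $P$.
\end{lemma}
\noindent{\bf Proof.}
Put $u = \max \proj(P) - \med(P)$ and $u' = \med(P') - \min \proj(P')$. If $u \leq u'$, translate $P'$ so that $\min \proj(P')$ is any element of $\proj(P)$ above $\med(P)$. If $u > u'$, translate it so that $\max \proj(P)$ is any element of $\proj(P')$ below $\med(P')$. In each case there are at least $V$ choices, \eqref{e.follow} holds, and the two projections intersect. For each choice, take the largest integer $j$ such that $P'+je_1$ meets $P$. Then $P'+(j+1)e_1$ follows $P$. \qed

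\medskip
\noindent{\bf Proof of Theorem~\ref{t.general}.}
Consider a sequence $(P_1,\ldots,P_k)$ in which each polygon follows its predecessor. By~\eqref{e.follow}, the medians increase, and $\proj(P_i) < \med(P_{i+1}) < \proj(P_l)$ whenever $l \geq i+2$. The polygons are therefore pairwise disjoint.

Choose by a fixed rule a linking edge parallel to $e_1$ between each consecutive pair. Call its endpoints the exit of $P_i$ and the entry of $P_{i+1}$. Let the entry of $P_1$ be a vertex of minimal projection, and the exit of $P_k$ one of maximal projection. The entry of each $P_i$ projects below $\med(P_i)$ and the exit above it. These two vertices are thus distinct, and they split $P_i$ into two arcs.

Let $A$ be the walk that uses one arc of each polygon and all the linking edges. Let $B$ use the other arcs and the same linking edges. Each is self-avoiding, and $|A|+|B| = \sum_i |P_i| + 2(k-1)$. The pair $(A,B)$ determines the sequence. Indeed, when the walks start at the same point, their common edges are exactly the links, and their other edges form the polygons, which $A$ visits in order.

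Write $Z(z) = \sum_{P \in \cQ} z^{|P|}$. For $0<z<1/\mu$, Lemma~\ref{l.follow} now gives
$$
Z(z)^k (z^2 V)^{k-1} \leq \chi(z)^2 < \infty \qquad \text{for all $k$.}
$$
Hence $Z(z)z^2V \leq 1$. Letting $z \uparrow 1/\mu$ yields~\eqref{e.dyadic}. \qed

\section{Foldable cuts are few}\label{s.fold}

For the rest of this part, $d=2$. We write $x(v)$ for the first coordinate of $v$, and call a set $\{x = \text{constant}\}$ a column.

\subsection{Cuts, blocks and folds}

\begin{definition}
A time $a \in [1,|\gamma|]$ is a \emph{cut} of the walk $\gamma$ if
\begin{itemize}
\item each of $\gamma_{a-1}$ and $\gamma_a$ lies strictly to the right of all vertices that precede it;
\item and $x(\gamma_i) \geq x(\gamma_a)$ for all $i \geq a$.
\end{itemize}
The \emph{level} of the cut is $x_a = x(\gamma_a)$. A walk $\beta$ is a \emph{block} if $|\beta|$ is a cut and $x(\beta_i) \geq x(\beta_0)$ for all $i$. A block is \emph{irreducible} if it has no other cut. Let $b_m$ be the number of blocks of length $m$, with $b_0=1$.
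\end{definition}

At a cut $a$, step $a$ equals $e_1$, and it is the only step between the two columns that it joins. Levels increase strictly with time. The subwalk between two cuts is a block, and replacing it by any other block preserves self-avoidance.

Concatenations of blocks are blocks, so that $b_lb_m \leq b_{l+m}$ and hence $b_m \leq \mu^m$. Each block factors uniquely, at its cuts, into irreducible blocks. If $\Lambda(z)$ is the generating function of the latter, then $\sum_k \Lambda(z)^k \leq \chi(z) < \infty$ for $z<1/\mu$. Thus $\Lambda(1/\mu) \leq 1$, and
\begin{equation}\label{e.mass}
\text{for each $k$, the blocks with exactly $k$ cuts have total weight at most one.}
\end{equation}

\begin{definition}
To \emph{fold} $\gamma$ downwards (or upwards) at a cut $a$, replace step $a$ by $-e_2$ (or $e_2$) and change the sign of every later horizontal step. The cut is \emph{foldable} if one of these two folds gives a self-avoiding path.
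\end{definition}

A foldable cut remains foldable in any subwalk that contains its step.

\begin{proposition}\label{p.fold}
Let $\eps \in (0,1)$. For all large $n$ and all $m \leq n$, at most $n^{-10}b_m$ blocks of length $m$ have more than $n^\eps$ foldable cuts.
\end{proposition}

The proof has two steps. First, planarity shows that two nearby folds in the same direction may be made at once. They create a zigzag, after which the walk again moves to the right. Second, many zigzags are made in a way that can be undone from a little information about the \emph{times} at which they occur.

\subsection{Two folds make a zigzag}

Suppose that a walk has one endpoint in its leftmost column and the other in its rightmost. Extend it by outward horizontal rays from these endpoints. The resulting curve divides the plane into two open components, which we call the regions \emph{above} and \emph{below} the walk.

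\begin{lemma}\label{l.zigzag}
Let $\beta$ be a block of length $m$ with $x(\beta_0)=0$ and $x(\beta_m) = W$. Let $s<a<b<t$ be cuts, put $\rho = x_b-x_a$, and suppose that
$$
\rho \leq x_a - x_s < W - x_a \qquad \text{and} \qquad \rho \leq x_t - x_b < x_b \, .
$$
If the downward folds at $a$ and at $b$ are each self-avoiding, then so is the path obtained by making both.
\end{lemma}
\noindent{\bf Proof.}
The doubly folded path has three legs: $\beta_{[0,a-1]}$; the image $\eta$ of $\beta_{[a,b-1]}$; and the image $\zeta$ of $\beta_{[b,m]}$. The first lies in $\{x \leq x_a-1\}$ and the third in $\{x \geq x_a-\rho\}$. The second runs from column $x_a-1$ to column $x_a - \rho$, staying between them. Two legs can therefore meet only in the strip $\Sigma = \{x_a-\rho-\frac12 \leq x \leq x_a - \frac12\}$. We claim that, within $\Sigma$, the first leg is above $\eta$ and the third is below it.

Make the fold at $a$ alone, and let $\psi$ be the image of $\beta_{[a,m]}$. It runs from column $x_a-1$ to column $2x_a-1-W < x_s$. The walk $\beta_{[s,a-1]}$ lies in columns $x_s,\ldots,x_a-1$, so it misses both rays of $\psi$. It misses $\psi$ by hypothesis. Its last vertex is one unit above the start of $\psi$, and the rightward ray from this vertex misses the extension of $\psi$. Hence $\beta_{[s,a-1]}$ is above $\psi$. Within $\Sigma$, the extensions of $\psi$ and $\eta$ coincide. Since $x_a-x_s \geq \rho$, the part of $\beta$ before time $s$ has no vertex in $\Sigma$. This proves the claim for the first leg.

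Now make the fold at $b$ alone. The image of $\beta_{[b,t-1]}$ lies in columns $2x_b-x_t,\ldots,x_b-1$, and $2x_b-x_t>0$. It misses the extension of $\beta_{[0,b-1]}$ and starts one unit below $\beta_{b-1}$. It is therefore below $\beta_{[0,b-1]}$. The image of $\beta_{[t,m]}$ lies strictly to the left of column $x_a$, since $x_t-x_b \geq \rho$. Thus, in the columns of $\beta_{[a,b-1]}$, the whole image of $\beta_{[b,m]}$ is below $\beta_{[a,b-1]}$. The further fold at $a$ reflects these two paths in a vertical line and translates them, giving $\zeta$ and $\eta$. This proves the claim for the third leg. \qed

\subsection{Proof of Proposition~\ref{p.fold}}

Set
$$
K = \lceil n^{\eps/3} \rceil \, , \quad D = \lceil 3/\eps \rceil + 1 \, , \quad j = \lceil 36/\eps \rceil \, , \quad J = 2(5j+4)\big(\lfloor \log_2 n \rfloor +1\big) \, .
$$
By reflection in the horizontal axis, and at the cost of a factor of two, it suffices to count the blocks $\beta$ of length $m$ having more than $n^\eps/2$ cuts at which the downward fold is self-avoiding. Call these blocks \emph{bad}. Fix one, with $x(\beta_0)=0$ and $x(\beta_m)=W$.

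\emph{Keeping away from the ends.}
Discard the cut $m$. Classify the other downward foldable cuts $a$ according to whether $x_a \leq W/2$ and to the value of $\lfloor \log_2 \min\{x_a,W-x_a\} \rfloor$. Some class $S$ has $|S| \geq cn^\eps/\log n$, and
\begin{equation}\label{e.whitney}
|x_a - x_b| < \min\{x_a,W-x_a\} \qquad \text{for all $a,b \in S$.}
\end{equation}

\emph{Choosing a time scale.}
Consider the tree of $K$-adic intervals of integers whose root is $[0,K^D)$. The root contains $[0,n]$. Call an interval \emph{heavy} if it contains at least $K$ elements of $S$. The root is heavy, and singletons are not. Every element of $S$ therefore lies in a child of a heavy interval that is not itself heavy. If each interval had fewer than $J$ heavy children, there would be at most $DJ^D$ heavy intervals, and so $|S| \leq DJ^DK^2$. This is false for large $n$. Hence some interval has at least $J$ heavy children.

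\emph{Choosing separated pairs.}
Group the first $J$ of these children into $J/2$ consecutive pairs. Define the span of a pair to be the difference between the greatest and least levels of its elements of $S$. Spans lie in $[1,n]$, so for some $\rho \geq 1$ there are $5j+4$ pairs with span in $[\rho,2\rho)$. List them in order and keep numbers $5,10,\ldots,5j$. Write $(I_i,I_i')$ for the $i$th pair kept, and put $\tau_i = \min I'_i$.

Choose any $a_i \in S \cap I_i$ and $b_i \in S \cap I'_i$ for $1 \leq i \leq j$. (In this proof, $b_i$ with index $i$, $1$ or $j$ denotes such a cut.) There are at least $K^{2j}$ choices. With $s = \min S$ and $t = \max S$, each satisfies $a_i < \tau_i \leq b_i$ and
\begin{equation}\label{e.gaps}
x_{b_i} - x_{a_i} < 2\rho \, , \qquad \min\big\{ x_{a_1} - x_s \, , \ x_{a_{i+1}} - x_{b_i} \, , \ x_t - x_{b_j} \big\} \geq 4\rho \, .
\end{equation}

\emph{Folding.}
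Fold $\beta$ downwards at all $2j$ chosen cuts, and call the result $\beta'$. It consists of $j+1$ forward legs alternating with $j$ backward legs. By~\eqref{e.gaps}, distinct backward legs occupy disjoint sets of columns. Each column meets either at most one leg, or else one backward leg and its two neighbours. Lemma~\ref{l.zigzag} applies to $(s,a_i,b_i,t)$, by~\eqref{e.whitney} and~\eqref{e.gaps}, and shows that these three legs are disjoint. So $\beta'$ is self-avoiding.

The first gap in~\eqref{e.gaps} ensures that $\beta'$ stays in $\{x \geq 0\}$. The last gap, together with $t \leq m-1$, ensures that each of its last two vertices is strictly to the right of all earlier ones. Thus $\beta'$ is a block of length $m$.

\emph{Unfolding.}
The vertex $\beta'_{\tau_i-1}$ lies on the $i$th backward leg. Consequently,
\begin{itemize}
\item $a_i-1$ is the first time at which $x(\beta'_\cdot)$ attains its maximum over $[0,\tau_i-1]$;
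\item $b_i-1$ is the first time in $[\tau_i-1,m]$ at which $x(\beta'_\cdot)$ attains its minimum over this interval.
\end{itemize}
So $\beta'$ and $(\tau_1,\ldots,\tau_j)$ determine the chosen cuts, and hence $\beta$. The $\tau_i$ are left endpoints of children of a single interval that meets $[0,n]$. There are at most $(D+1)(n+1)K^j$ such sequences. Therefore
$$
K^{2j} \cdot \#\{\text{bad blocks of length $m$}\} \leq (D+1)(n+1)K^j \cdot \#\{\text{blocks of length $m$}\} \, .
$$
Since $K^j \geq n^{12}$, the proposition follows. \qed

\subsection{A first application: Theorem~\ref{t.endpoint}}

\noindent{\bf Proof of Theorem~\ref{t.endpoint}.}
Fix $\eps \in (0,1)$ and let $n$ be large. Suppose that an $n$-step walk $\gamma$ has more than $n^\eps+1$ foldable cuts, the first being $s$ and the last $t$. Then the block $\gamma_{[s,t]}$ has more than $n^\eps$ foldable cuts. This block may be replaced by any other of the same length. By Proposition~\ref{p.fold} and a sum over $(s,t)$, there are at most $n^{-8}c_n$ such walks.

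Among $n$-step walks from the origin, let $\mathcal{E}$ be the set with $|x(\gamma_n)| \geq n^{1/2}/4$. Let $\mathcal{A}$ be the set whose rightmost column is at least $n^{1/2}/4$ to the right of both endpoints. By symmetry, at least half of all walks have horizontal extent at least $n^{1/2}-1$. Each of these lies in $\mathcal{E}$, in $\mathcal{A}$, or in the mirror image of $\mathcal{A}$. Hence $|\mathcal{E}|+2|\mathcal{A}| \geq c_n/2$.

For $\gamma \in \mathcal{A}$, let $a-1$ be the time of the first visit to the rightmost column. Step $a$ is vertical. Replace it by $e_1$ and change the sign of every later horizontal step. The result $\gamma'$ is a walk in $\mathcal{E}$, the time $a$ is a cut of $\gamma'$, and a fold at $a$ recovers $\gamma$. So $\gamma'$ has at most two preimages for each of its foldable cuts. This gives
$$
|\mathcal{A}| \leq 2(n^\eps+1)|\mathcal{E}| + 2n \cdot n^{-8}c_n \, ,
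$$
and thus $|\mathcal{E}| \geq c\, n^{-\eps}c_n$. \qed

\section{Three polygons: deriving Theorem~\ref{t.planar}}\label{s.planar}

The width of a polygon is $\xmax - \xmin$, the difference between its extreme first coordinates. Its height is defined similarly. Call a polygon \emph{pointed} if its leftmost and rightmost columns each contain exactly two of its vertices, and thus one of its edges.

Fix $\delta = 1/200$. For real $w,h \geq 1$, let $\cQ_{w,h}$ be the set of pointed polygons with width in $[w,(1+\delta)w)$ and height in $[h,2h)$. Let $Z_{w,h}$ be its total weight. Each element of $\cQ_{w,h}$ has length at most $7wh$.

\begin{proposition}\label{p.box}
Let $\eps \in (0,1)$. For all large $w$ and all $h \in [1,2w]$, we have $Z_{w,h} \leq C(wh)^{-2/3+\eps}$.
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{t.planar}.}
At the cost of a factor of two, consider only polygons whose width is at least their height. Replace the lowest edge in the leftmost column by a three-edge detour to the left, and do likewise on the right. This map is injective, adds four to the length, and gives a pointed polygon. If the original length is at least $N$, the image lies in some $\cQ_{w,h}$ with $w$ a power of $1+\delta$, $h \leq 2w$ a power of two, and $wh \geq N/7$. There are $O(l)$ such pairs with $2^l \leq wh < 2^{l+1}$. Summing Proposition~\ref{p.box} gives the tail bound, and Lemma~\ref{l.tail} gives the rest. \qed

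Here is the plan for Proposition~\ref{p.box}. A pointed polygon splits at its two extreme edges into two walks with opposite displacements. If the displacement is spread over $V$ values, then releasing this constraint multiplies the weight by $V$. We do not know that it is spread for a single polygon. We therefore use a chain of three, in which the middle polygon allows the outer two to take $V \approx wh$ relative positions. The chains have weight about $Z_{w,h}^3V$, and the released pairs have weight at least about $Z_{w,h}^3V^2$. Proposition~\ref{p.fold} will show that the latter weight is at most $(wh)^{o(1)}$.

From now on $\eps$, $w$ and $h$ are fixed, with $w$ large. We write
$$
\cQ = \cQ_{w,h} \, , \quad Z = Z_{w,h} \, , \quad V = \lceil wh/4 \rceil \, , \quad r = \lfloor \delta w \rfloor \, , \quad n = \lceil 60wh \rceil \, .
$$
Sums and differences of polygons are Minkowski sums and differences of their vertex sets.

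\subsection{Placing the polygons}

\begin{definition}
Let $P_1,P_2 \in \cQ$, with $P_1$ in a fixed position. A point $v \in \Z^2$ is \emph{reachable} if $x(v) \geq \xmax(P_1)+5\delta w$ and some translate of $P_2$ contains $v$ and meets $P_1$. The pair $(P_1,P_2)$ is \emph{good} if at least $V$ points are reachable.
\end{definition}

\begin{lemma}\label{l.good}
For any $P_1,P_2 \in \cQ$, one of the four maps $g(x,y) = (\pm x,\pm y)$ makes $(gP_1,P_2)$ good.
\end{lemma}
\noindent{\bf Proof.}
Take an arc $\alpha$ of $P_1$ from its bottom row to its top row, with displacement $a=(a_1,a_2)$. Take an arc $\alpha'$ of $P_2$ from its leftmost column to its rightmost, with displacement $a'=(a'_1,a'_2)$. Reflecting $P_1$ in a vertical line if necessary, we may assume that $a_1a'_2 \leq 0$. Then $|\det(a,a')| \geq a_2a'_1 \geq wh$.

For any $z \in \Z^2$, the periodic lattice paths $\alpha+\Z a$ and $z - \alpha' + \Z a'$ stay within bounded distance of two non-parallel lines. By planarity they share a vertex. So $\alpha+\alpha'$ meets every coset of $\Z a+\Z a'$, and $|P_1+P_2| \geq wh$.

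Position both polygons so that $\xmin=0$. The set $P_1+P_2$ meets at most $5h$ rows, so at most $5h(12\delta w+1) \leq wh/2$ of its points satisfy $|x-w|<6\delta w$. Hence one of the following cases occurs.

\emph{At least $wh/4$ points $z \in P_1+P_2$ have $x(z) \geq w+6\delta w$.} Let $v^-$ be a leftmost vertex of $P_2$. If $z=z_1+z_2$ with $z_i \in P_i$, then $P_2+z_1-v^-$ contains both $z_1$ and $z-v^-$. So $z-v^-$ is reachable.

\emph{At least $wh/4$ points $z \in P_1+P_2$ have $x(z) \leq w-6\delta w$.} Let $v^+$ be a rightmost vertex of $P_2$. The translate $P_2-z$ meets $-P_1$ and contains $v^+-z$. Since $\xmax(-P_1)=0$ and $x(v^+-z) \geq 6\delta w$, this point is reachable for $(-P_1,P_2)$. \qed

\begin{lemma}\label{l.place}
Let $P_1,P_2,P_3 \in \cQ$. Place $P_3$ with its lower leftmost vertex at a point that is reachable for $(P_1,P_2)$. Then some translate of $P_2$ is disjoint from $P_1$ and $P_3$ and is within graph distance three of each.
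\end{lemma}
\noindent{\bf Proof.}
For $i \in \{1,3\}$, the set $U_i = P_i-P_2$ consists of the $u$ for which $P_2+u$ meets $P_i$. Each $U_i$ is connected, and reachability implies that they intersect. So $U = U_1 \cup U_3$ is finite and connected.

Let $\partial U$ be the set of vertices in the infinite component of $\Z^2 \setminus U$ that neighbour $U$. For any finite connected $U$, this set is connected when diagonal steps are allowed~\cite{T13}. It contains a neighbour of $U_1$, just left of a leftmost vertex of $U$. It also contains a neighbour of $U_3$, just right of a rightmost vertex. Along a path in $\partial U$ between these two, we find $u$ neighbouring $U_1$ and $u'$ neighbouring $U_3$ with $\Vert u-u' \Vert_\infty \leq 1$. The translate $P_2+u$ is as required. \qed

\subsection{Encoding the chain by two walks}

Given the data of Lemma~\ref{l.place}, position $P_2$ as the lemma permits. Link it to each of $P_1$ and $P_3$ by a shortest lattice path. All choices are made by fixed rules. Since $P_1$ and $P_3$ are at distance at least $5\delta w$, the two links are disjoint and meet the polygons only at their endpoints. Moreover,
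$$
\xmin(P_2) \geq \xmin(P_3) - 3 - (1+\delta)w \geq \xmin(P_1) + 4\delta w - 3 \, ,
$$
and likewise $\xmax(P_2) \leq \xmax(P_3)-4\delta w+3$. Thus
\begin{equation}\label{e.ends}
\begin{gathered}
\text{$P_2$ and the links avoid the $r$ leftmost columns of $P_1$} \\
\text{and the $r$ rightmost columns of $P_3$.}
\end{gathered}
\end{equation}

Orient $P_1$ so that its leftmost edge $e^-$ points up, and $P_3$ so that its rightmost edge $e^+$ points down. Orient $P_2$ clockwise. Let $A$ start at the head of $e^-$ and follow $P_1$, the first link, $P_2$, the second link and $P_3$, until the tail of $e^+$. Let $B$ start at the head of $e^+$ and return along the remaining arcs and the same links to the tail of $e^-$. Both $A$ and $B$ are self-avoiding. We record four properties.

\begin{enumerate}
\item[(i)] \emph{The pair $(A,B)$ determines $(P_1,P_2,P_3)$ and the reachable point.} Start $B$ one unit below the end of $A$. The common edges then form the links. The other edges, with $e^-$ and $e^+$, form the three polygons.
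\item[(ii)] \emph{If $X$ is the displacement of $A$, then $-X$ is the displacement of $B$.} For given $(P_1,P_2,P_3)$, distinct reachable points give distinct values of $X$.
\item[(iii)] \emph{The end segments of $A$ and $B$ depend only on $P_1$ and $P_3$.} Here the end segments of each walk are its maximal initial and final subwalks lying within the $r$ extreme columns at the corresponding end, each taken up to translation. By~\eqref{e.ends}, two of the four segments join through $e^-$ to form an arc of $P_1$. The other two join through $e^+$ to form an arc of $P_3$.
\item[(iv)] \emph{Both $A \circ e_1$ and $\overline{B} \circ e_1$ are blocks}, where the bar denotes reflection in a vertical line. This holds because $P_1$ and $P_3$ are pointed. Their lengths sum to at most $|P_1|+|P_2|+|P_3|+8$, and each has width at most $3(1+\delta)w+1$.
\end{enumerate}

\subsection{Releasing the displacement}

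Let $\mathcal{B}$ be the set of blocks of length at most $n$ and width at most $7w$.

\begin{definition}
Let $\gamma \in \mathcal{B}$, and extend it periodically in both directions by concatenation. A cut $a$ of $\gamma$ is \emph{locally foldable} if it is foldable in the maximal subwalk of this extension that contains step $a$ and lies in columns $x_a-r,\ldots,x_a+r-1$. Let $\mathcal{S}$ be the set of pairs $(\gamma,a)$ with $\gamma \in \mathcal{B}$ such that $a$ and $|\gamma|$ are both locally foldable cuts. Set
$$
Y = \sum_{(\gamma,a) \in \mathcal{S}} \mu^{-|\gamma|} \, .
$$
\end{definition}

\begin{lemma}\label{l.lower}
We have $Y \geq c\, Z^3V^2$.
\end{lemma}
\noindent{\bf Proof.}
We may assume that $Z>0$. Let $Z_*$ be the sum of $\mu^{-\ell}$, with $\ell = |P_1|+|P_2|+|P_3|$, over the triples in $\cQ^3$ for which $(P_1,P_2)$ is good. The four maps in Lemma~\ref{l.good} preserve $\cQ$ and weight, so $Z_* \geq Z^3/4$.

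Sample such a triple with probability $\mu^{-\ell}/Z_*$. Then sample a point uniformly from a fixed set of $V$ reachable points, and form $(A,B)$. Write $H$ for Shannon entropy and $I$ for mutual information. By (i),
$$
H(A,B) = \log Z_* + \E[\ell] \log \mu + \log V \, .
$$
Let $T$ be the list of the four end segments. Given $T$, sample $B'$ from the conditional law of $B$, independently of $A$. Then $B'$ has the same end segments as $B$. So $T$ is a function of $(A,B')$, as it is of $(A,B)$, and
$$
H(A,B') = H(T)+H(A \mid T)+H(B \mid T) = H(A,B) + I(A;B \mid T) \, .
$$
By (ii), $X$ is a function of $A$ and also of $B$. Using (iii) and then (ii), we find that
$$
I(A;B \mid T) \geq H(X \mid T) \geq H(X \mid P_1,P_2,P_3) = \log V \, .
$$

Put $\gamma = A \circ e_1 \circ \overline{B'} \circ e_1$ and $a = |A|+1$. By (iv), $\gamma \in \mathcal{B}$. Since $B'$ and $B$ have the same law, $\E|\gamma| \leq \E[\ell]+8$. By (iii), the local downward fold at $a$ is an arc of $P_3$, and the local upward fold at $|\gamma|$ is the mirror image of an arc of $P_1$. Thus $(\gamma,a) \in \mathcal{S}$. This pair determines $(A,B')$, so Jensen's inequality gives
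$$
\log Y \geq H(\gamma,a) - \E|\gamma| \log \mu \geq \log Z_* + 2\log V - 8 \log \mu \, .
$$
This proves the lemma. \qed

\begin{lemma}\label{l.upper}
We have $Y \leq C n^{2\eps}\log n$.
\end{lemma}
\noindent{\bf Proof.}
Let $k(\gamma)$ be the number of cuts of $\gamma \in \mathcal{B}$, and $M(\gamma)$ the number of locally foldable ones. Cyclic permutation of the irreducible factors preserves $\mathcal{B}$, weight, $k$ and $M$. Among the $k(\gamma)$ cyclic shifts, exactly $M(\gamma)$ put a locally foldable cut last. Averaging over shifts gives
$$
Y = \sum_{\gamma \in \mathcal{B}} \mu^{-|\gamma|} \frac{M(\gamma)^2}{k(\gamma)} \, .
$$
By~\eqref{e.mass}, the blocks with $M(\gamma) \leq 16\delta^{-1}n^\eps$ contribute at most $Cn^{2\eps}\sum_{k \leq n} k^{-1}$.

Suppose that $M(\gamma) > 16\delta^{-1}n^\eps$. Cover the possible levels by at most $8/\delta$ intervals of $r$ consecutive integers. One of them contains the levels of more than $2n^\eps$ locally foldable cuts. Let $s$ and $t$ be the first and last of these. Each of them other than $s$ is foldable in $\gamma_{[s,t]}$, since this block is part of the subwalk that defines local foldability. By Proposition~\ref{p.fold}, the number of such $\gamma$ of length $m$ is at most
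$$
\sum_{1 \leq s<t \leq m} b_s \cdot n^{-10}b_{t-s} \cdot b_{m-t} \leq n^{-8}\mu^m \, .
$$
As $M^2/k \leq n$ and $m \leq n$, these blocks contribute at most $n^{-6}$ to $Y$. \qed

\medskip
\noindent{\bf Proof of Proposition~\ref{p.box}.}
Lemmas~\ref{l.lower} and~\ref{l.upper} give $Z^3(wh)^2 \leq C(wh)^{3\eps}$. \qed

\part{Closing probability upper bounds via trimming}\label{c.closing}

In this part, $d \geq 2$ is arbitrary. A polygon of any length $m>n$ can be trimmed to an $n$-step walk by deleting an arc. Many polygons may give the same walk. Section~\ref{s.trim} controls this multiplicity with weights whose logarithms telescope as the deleted arc moves around the polygon. Section~\ref{s.closing} deduces Theorem~\ref{t.closing}.

\section{The trimming inequality}\label{s.trim}

\subsection{First parts and loops}

Order $\Z^d$ lexicographically. Let $\first_j$ be the set of $j$-step walks that start at $0$ and have $0$ as their maximal vertex. Put
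$$
f_j = |\first_j| \qquad \text{and} \qquad F(j) = \log\big(f_j\mu^{-j}\big) \, .
$$
For even $m \geq 4$, let $\loops_m$ be the set of oriented polygons of length $m$ with maximal vertex $0$, written as sequences $\omega = (\omega_0,\ldots,\omega_m)$ with $\omega_0=\omega_m=0$. It has $q_m = 2p_m = y_m\mu^m$ elements. Write $\psap_m$ for the uniform law on it and $\E_m$ for the expectation.

For $0 \leq j \leq m-1$,
\begin{equation}\label{e.sandwich}
q_m \leq f_j f_{m-1-j} \leq c_{m-1} \, .
\end{equation}
For the first inequality, split $\omega$ into $\omega_{[0,j]}$ and the reversal of $\omega_{[j+1,m]}$. For the second, note that if $\phi \in \first_j$ and $\eta \in \first_{m-1-j}$, then $\phi$ and $-\eta$ meet only at $0$.

\subsection{The inequality}

\begin{proposition}\label{p.trim}
Let $G$ be a finite set of even integers, each at least four, and let $1 \leq L \leq n$. Then
$$
c_n\mu^{-n} \geq L \sum_{m \in G,\, m>n} y_m \exp\bigg\{ -\frac{1}{L} \sum_{i=0}^{m-n-1} \Big( F(L+i)+F(m-1-i)+\log \frac{|G|}{y_m} \Big) \bigg\} \, .
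$$
\end{proposition}
\noindent{\bf Proof.}
Let $\lambda = \sum_{m \in G} \psap_m$, a measure of total mass $|G|$. For a walk $\phi$, let $\lambda(\phi)$ be the mass of the loops that begin with $\phi$.

Fix $j \in [0,L-1]$. Given $m \in G$ with $m>n$, and $\omega \in \loops_m$, define
$$
\phi = \omega_{[0,j]} \, , \qquad \psi = \omega_{[0,j+m-n]} \, , \qquad \eta = \text{the reversal of } \omega_{[j+m-n,m]} \, .
$$
The walks $\phi$ and $\eta$ meet only at $0$. The reversal of $\phi$ followed by $\eta$ is an $n$-step walk whose maximal vertex is visited at time $j$.

Consider all the loops, of all lengths in $G$, that give the same pair $(\phi,\eta)$. They give distinct walks $\psi$, each of which extends $\phi$ and ends at the last vertex of $\eta$. Since each $\psi$ is self-avoiding, none is an initial segment of another. The sets of loops that begin with them are therefore disjoint, and $\sum \lambda(\psi) \leq \lambda(\phi)$. Dividing by $\lambda(\phi)$ and summing over $(\phi,\eta)$ and $j$, we obtain
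\begin{equation}\label{e.kraft}
c_n \geq \sum_{m \in G,\, m>n} q_m \sum_{j=0}^{L-1} \E_m \bigg[ \frac{\lambda(\omega_{[0,j+m-n]})}{\lambda(\omega_{[0,j]})} \bigg] \, .
\end{equation}

Fix $m$, put $t=m-n$, and set $u(j) = -\E_m \log \lambda(\omega_{[0,j]})$ for $0 \leq j \leq m-1$. By Jensen's inequality, the inner sum in~\eqref{e.kraft} is at least
\begin{equation}\label{e.telescope}
L \exp\bigg\{ -\frac1L \sum_{j=0}^{L-1} \big(u(j+t)-u(j)\big) \bigg\} = L \exp\bigg\{ -\frac1L \sum_{i=0}^{t-1} \big(u(L+i)-u(i)\big) \bigg\} \, .
\end{equation}
Since $\lambda \geq \psap_m$, the quantity $u(j)$ is at most the entropy of $\omega_{[0,j]}$ under $\psap_m$. Thus $u(j) \leq \log f_j$. On the other hand, any $\phi \in \first_j$ begins at most $f_{m-1-j}$ elements of $\loops_m$. Hence
$$
e^{-u(j)} \leq \E_m \lambda(\omega_{[0,j]}) \leq \frac{f_{m-1-j}}{q_m} \sum_{\phi \in \first_j} \lambda(\phi) \leq \frac{|G| f_{m-1-j}}{q_m} \, .
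$$
Together these bounds give
$$
u(L+i)-u(i) \leq L \log \mu + F(L+i)+F(m-1-i)+\log \frac{|G|}{y_m} \, .
$$
Substitute this into~\eqref{e.telescope} and~\eqref{e.kraft}, and use $q_m\mu^{-t} = y_m\mu^n$. \qed

\section{Proving Theorem~\ref{t.closing}}\label{s.closing}

In the present notation,~\eqref{e.close} reads
\begin{equation}\label{e.closey}
\psaw_{m-1}(\Gamma \closes) = \frac{mq_m}{c_{m-1}} = \frac{\mu\, m\, y_m}{c_{m-1}\mu^{-(m-1)}} \, .
\end{equation}

\subsection{The summed bound}

No polynomial bound on $f_j\mu^{-j}$ is available to control the exponential in Proposition~\ref{p.trim}. We use instead the fact that two lengths with non-negligible closing probability force $F$ to be almost periodic.

\medskip
\noindent{\bf Proof of Theorem~\ref{t.closing}(1).}
We may take $N$ to be large. Let $G$ be the set of even $m \in (N,2N]$ with $\psaw_{m-1}(\Gamma \closes) \geq 1/N$. The other lengths contribute at most one to the sum, so we may assume that $G$ is not empty. Put $T = \max G - \min G$. If $T < \log N$, then $|G| \leq 1+\log N$ and we are done. Assume then that $T \geq \log N$.

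For $m \in G$ and $0 \leq j \leq m-1$, the relations~\eqref{e.classical},~\eqref{e.sandwich} and~\eqref{e.closey} give
$$
\frac{\mu^{m-1}}{2N^2} \leq \frac{c_{m-1}}{2N^2} \leq q_m \leq f_jf_{m-1-j} \leq c_{m-1} \leq 2N^2q_m \leq 4dN^2\mu^m \, .
$$
Therefore
\begin{equation}\label{e.reflect}
|\log y_m| \leq C \log N \qquad \text{and} \qquad |F(j)+F(m-1-j)| \leq C \log N \, .
\end{equation}
Apply the second bound with $(m,j)$ equal to $(\min G,j)$ and to $(\max G,j+T)$. The term $F(m-1-j)$ is the same in both cases, so
\begin{equation}\label{e.period}
|F(j+T)-F(j)| \leq C \log N \qquad \text{for $0 \leq j \leq N$.}
\end{equation}
Let $L = T \lfloor N/T \rfloor$, which lies in $[N/2,N]$. For $0 \leq i \leq T$ and $m \in G$, we use~\eqref{e.period} $L/T$ times and then~\eqref{e.reflect} to find that
\begin{equation}\label{e.drift}
\frac1L \Big( F(L+i)+F(m-1-i)+\log\frac{|G|}{y_m} \Big) \leq \frac{C \log N}{T} \, .
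\end{equation}

Partition $G$ into at most $1+\log N$ sets, each of diameter at most $T/\log N$. Let $m_1<\cdots<m_k$ be the elements of one of them, and put $Y_l = y_{m_l}+\cdots+y_{m_k}$. Apply Proposition~\ref{p.trim} with $n=m_l-1 \geq L$, keeping only the terms $m_l,\ldots,m_k$. For these terms $m-n \leq 2T/\log N$, so~\eqref{e.drift} bounds the exponential below by a constant. Hence $c_n\mu^{-n} \geq cNY_l$. By~\eqref{e.closey},
$$
\psaw_{m_l-1}(\Gamma \closes) \leq C \frac{y_{m_l}}{Y_l} \, .
$$
For $l<k$ we have $y_{m_l}/Y_l = 1-Y_{l+1}/Y_l \leq \log(Y_l/Y_{l+1})$. By the first bound in~\eqref{e.reflect},
$$
\sum_{l=1}^k \psaw_{m_l-1}(\Gamma \closes) \leq C\Big(1+\log\frac{Y_1}{Y_k}\Big) \leq C \log N \, .
$$
Summing over the sets of the partition gives the bound $C(\log N)^2$.

It follows that at most $CN(\log N)^{-\eps}$ integers $n \in [N,2N)$ have closing probability above $n^{-1}(\log n)^{2+\eps}$. This proves the density statement. \qed

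\subsection{The bound at every length}

\noindent{\bf Proof of Theorem~\ref{t.closing}(2).}
We may assume that $n$ is large and odd, and that $\psaw_n(\Gamma \closes) \geq 1/n$. Put $m_0=n+1$. By~\eqref{e.closey} and $c_n \geq \mu^n$, we have $y_{m_0} \geq m_0^{-3}$. Let $G$ be the set of even integers in $[m_0,m_0+(m_0/\log m_0)^{1/2}]$. Lemma~\ref{l.persist} gives $y_m \geq c\,y_{m_0}$ for $m \in G$.

Apply Proposition~\ref{p.trim} with $L=n$. Since $f_j \leq c_j$, we have $F(j) \leq Cj^{1/2}$ by~\eqref{e.classical}. Each sum over $i$ thus has at most $n^{1/2}$ terms, each at most $Cn^{1/2}$. The exponentials are bounded below by a constant, and so $c_n\mu^{-n} \geq c\,n|G|y_{m_0}$. By~\eqref{e.closey},
$$
\psaw_n(\Gamma \closes) \leq \frac{C}{|G|} \leq C n^{-1/2}(\log n)^{1/2} \, ,
$$
as claimed. \qed

\begin{thebibliography}{99}

\bibitem{DGHM} H.~Duminil-Copin, A.~Glazman, A.~Hammond and I.~Manolescu. On the probability that self-avoiding walk ends at a given point. \emph{Ann. Probab.} 44 (2016), 955--983.

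\bibitem{DH13} H.~Duminil-Copin and A.~Hammond. Self-avoiding walk is sub-ballistic. \emph{Comm. Math. Phys.} 324 (2013), 401--423.

\bibitem{HW62} J.~M.~Hammersley and D.~J.~A.~Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. \emph{Quart. J. Math. Oxford Ser. (2)} 13 (1962), 108--110.

\bibitem{H15} A.~Hammond. On self-avoiding polygons and walks: counting, joining and closing. arXiv:1504.05286.

\bibitem{H18} A.~Hammond. An upper bound on the number of self-avoiding polygons via joining. \emph{Ann. Probab.} 46 (2018). arXiv:1808.09032.

\bibitem{H19a} A.~Hammond. On self-avoiding polygons and walks: the snake method via pattern fluctuation. \emph{Trans. Amer. Math. Soc.} 372 (2019). arXiv:1808.09597.

\bibitem{H19b} A.~Hammond. On self-avoiding polygons and walks: the snake method via polygon joining. \emph{Electron. J. Probab.} 24 (2019), no.~49, 1--43.

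\bibitem{HS92} T.~Hara and G.~Slade. Self-avoiding walk in five or more dimensions. I. The critical behaviour. \emph{Comm. Math. Phys.} 147 (1992), 101--136.

\bibitem{K63} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4 (1963), 960--969.

\bibitem{LW49} L.~H.~Loomis and H.~Whitney. An inequality related to the isoperimetric inequality. \emph{Bull. Amer. Math. Soc.} 55 (1949), 961--962.

\bibitem{Lu26} Z.~Lu. A power improvement of the Hammersley--Welsh bound for square-lattice self-avoiding walks. arXiv:2612.12470.

\bibitem{M91} N.~Madras. Bounds on the critical exponent of self-avoiding polygons. In \emph{Random Walks, Brownian Motion, and Interacting Particle Systems}, Birkh\"auser, 1991, 359--371.

\bibitem{M95} N.~Madras. A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons. \emph{J. Statist. Phys.} 78 (1995), 681--699.

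\bibitem{M14} N.~Madras. A lower bound for the end-to-end distance of the self-avoiding walk. \emph{Canad. Math. Bull.} 57 (2014), 113--118.

\bibitem{MS93} N.~Madras and G.~Slade. \emph{The Self-Avoiding Walk}. Birkh\"auser, 1993.

\bibitem{N82} B.~Nienhuis. Exact critical point and critical exponents of $O(n)$ models in two dimensions. \emph{Phys. Rev. Lett.} 49 (1982), 1062--1065.

\bibitem{OAI} OpenAI. \emph{Radial transfer estimates and polygon length laws for honeycomb walks} and \emph{Mass and covering exponents for fixed-length honeycomb walks}. Preprints, 2026, \url{https://github.com/openai/math}.

\bibitem{T13} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013), 475--480.

\end{thebibliography}

\end{document}
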